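\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\bj}{\bar\jmath}
\newcommand{\g}{\mathfrak g}
\newcommand{\cL}{\mathcal L}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\sgn}{\mathop{\rm sgn}}
\renewcommand{\Re}{\mathop{\rm Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\bf Spin superdiffusion in quantum integrable chains\\[2mm] with $GL(N)$-invariant $R$-matrix}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{6mm}

\begin{abstract}
We consider the time-dependent spin correlation function of the $SU(N)$-invariant Heisenberg chain, and of other chains
with Yangian symmetry, at positive temperature. We prove that spin transport is neither ballistic nor diffusive.
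The spin Drude weight vanishes at every temperature. The Green--Kubo integral, cut off at time $t$, grows at least as
$t^{1/7}$. The latter bound holds for all these chains at high temperature, and for the spin-$\frac12$ Heisenberg chain at every
temperature. For an open chain of $L$ sites at infinite temperature we obtain the upper bound $L^{3/2}$ on the time in which the
polarizations of the two ends equalize. This is the time scale predicted by Kardar--Parisi--Zhang scaling.
\end{abstract}

\section{Introduction}

Form factors of integrable models are computed in order to understand correlation functions. For the spin-$\frac12$
Heisenberg chain they are given by determinants \cite{KMT}. Belliard, Pakuliak, Ragoucy and Slavnov found determinant formulas
in the $GL(3)$-invariant case \cite{BPRS,PRS,PRSzero}, with the correlation functions of the $SU(3)$ chain as the intended application.
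Other determinant formulas, valid in any rank, come from separation of variables \cite{GPR}, and static correlations on a few sites
were studied by functional equations \cite{BHN,RK}. At positive temperature a time-dependent correlation function is a
sum of exponentially many products of form factors, and its long-time behavior is very hard to extract from this sum.

This behavior has become one of the main questions about isotropic chains. Numerical work on the spin-$\frac12$ chain
\cite{Zni,LZP17,LZP19} indicates that spin spreads over a distance $t^{2/3}$, as in the Kardar--Parisi--Zhang (KPZ) class.
The same exponent was observed experimentally \cite{Scheie,Wei}. Generalized hydrodynamics explains it \cite{IDMP,GV} and predicts it
for the $SU(N)$ chain and other integrable chains with non-Abelian symmetry \cite{IDGVW}. Two qualitative statements underlie this picture:
the spin Drude weight is zero, and the spin diffusion constant is infinite. The existing arguments for the first
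\cite{Zotos,CPC} and for the second \cite{IDMP,GV} rely on the string hypothesis or on hydrodynamic assumptions.
On the rigorous side, Prosen \cite{Prosen} obtained a positive, but finite, lower bound on the diffusion constant at infinite temperature.
Further lower bounds, and conditional bounds on superdiffusion exponents, are given in \cite{MKP,Doyon}.
To our knowledge, neither statement has been proved, even for spin $\frac12$ at infinite temperature.

In this article we prove both, with quantitative bounds. We do not sum the form factor series. We use instead the first two
modes of the monodromy matrix: the total spin, which gives the zero modes of \cite{PRSzero}, and the bilocal Yangian generator.
The use of this generator to bound transport is due to Prosen \cite{Prosen}, and his work is the closest to ours.
We add two constructions. For the lower bound, we correct a truncated Yangian generator by a term built from the time evolution
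of the current. The slower the transport, the longer the corrected operator lives, and the more current it carries.
This feedback is a rigorous counterpart of the self-consistent argument of \cite{GV}. It enters a
variational inequality of the type used for exclusion processes in \cite{LQSY}. For the upper bound, we show that the product of the two modes
exhibits the current as a time derivative, up to terms that local observables do not see.

The plan of the paper is the following. Section~\ref{S-B} describes the models and the correlation functions.
The results are stated in section~\ref{S-R}. The lower and the upper bounds are derived in sections~\ref{S-L} and~\ref{S-U}.
In section~\ref{S-O} we study the static coefficient that enters the lower bound, and we treat the open chain.
Appendix~\ref{A} collects the estimates for static expectation values.

\section{General background\label{S-B}}

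\subsection{The $GL(N)$-invariant chain and its generalizations}

Let $\g$ be a compact simple Lie algebra and $V$ a nontrivial irreducible unitary representation of $\g$. We choose Hermitian generators
$S^a$ with
\begin{equation}
[S^a,S^b]=if^{abc}S^c,\qquad f^{abc}f^{dbc}=\theta\,\delta^{ad},\qquad\theta>0,
\end{equation}
where $f^{abc}$ is totally antisymmetric and repeated indices are summed. A \emph{vector observable} is a family
$A=(A^a)$ that transforms in the adjoint representation. We put $A\cdot B=A^aB^a$ and $(A\times B)^a=f^{abc}A^bB^c$.

Each site $x\in\mathbb Z$ carries a copy of $V$, and the Hamiltonian is $H=\sum_xh_{x,x+1}$. We assume throughout that
$h$ is Hermitian and satisfies
\begin{equation}\label{Y}
[h_{12},S_1+S_2]=0,\qquad h_{12}=h_{21},\qquad i[h_{12},S_1\times S_2]=\lambda(S_1-S_2),\quad\lambda\ne0.
\end{equation}

The main example is the $SU(N)$ chain, $N\ge2$. Here $V=\mathbb C^N$ and $h=\pm P$, where $P=\frac1N+2S_1\cdot S_2$ is the permutation.
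Since $i[P,S_1]=-2S_1\times S_2$ and $[P,[P,S_1]]=2(S_1-S_2)$, the relations \eqref{Y} hold with $\lambda=\pm1$.
This chain comes from the matrix $R(u)=1+P/u$. The coefficients of $u^{-1}$ and $u^{-2}$ in the monodromy matrix
$R_{0n}(u)\cdots R_{01}(u)$ are expressed through
\begin{equation}\label{MQ}
M_n=\sum_{x=1}^nS_x,\qquad Q_n=\sum_{1\le x<y\le n}S_x\times S_y .
\end{equation}
More generally, the last relation in \eqref{Y} is the term linear in $u$ in the statement that a regular $R$-matrix intertwines two
evaluation modules of the Yangian \cite{Dri}. Thus \eqref{Y} also holds, for instance, for the integrable chains of higher spin and for the $SO(N)$
chain in the vector representation.

\subsection{Notation}

We write $A_x$ for the translate of $A$ by $x$ sites, $A(t)=e^{itH}Ae^{-itH}$, and $\dot A=i[H,A]$. The operator norm is $\|A\|_\infty$.
The spin at the origin is $S=S_0$, and the spin current $j=j_0$ is defined by
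\begin{equation}\label{cur}
j_x=i[h_{x,x+1},S_{x+1}]=-i[h_{x,x+1},S_x],\qquad \dot S_x=j_{x-1}-j_x .
\end{equation}
The letters $C$, $c$, $K$ denote positive constants that depend only on the model and on the inverse temperature $\beta\in[0,\infty)$.
The values of $C$ and $c$ may change from line to line.

An observable is \emph{localized} if it can be approximated by observables supported in $[-n,n]$ with an error exponentially small in $n$.
For $t\ge1$ we call it \emph{$t$-localized} if its norm is at most $C$ and this error is at most $Ce^{-cn}$ for all $n\ge Kt$.

\subsection{The thermal state}

The Gibbs states of finite intervals converge to a state $\av{\,\cdot\,}$ \cite{Araki}. It is invariant under translations,
reflections, the time evolution and the action of $\g$. Hence vector observables have zero mean, and
$\av{A^aB^b}=\delta^{ab}\av{A\cdot B}/\dim\g$. We use three standard facts.

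\begin{itemize}
\item[(i)] Clustering \cite{Araki,BCP}. If $A$ is supported in $(-\infty,x]$ and $B$ in $[x+d,\infty)$, then
\begin{equation}\label{cl}
|\av{AB}-\av A\av B|\le C\|A\|_\infty\|B\|_\infty e^{-cd}.
\end{equation}
For small $\beta$ the constants can be chosen uniformly. Expectations of local observables are continuous in $\beta$.
\item[(ii)] The Lieb--Robinson bound \cite{LR}. The time evolution preserves the class of localized observables,
and $j(s)$ is $t$-localized for $|s|\le t$.
\item[(iii)] For a local observable $A$, the function $A(z)$ is entire, its values are localized (locally uniformly in $z$), and
$\av{AB}=\av{B\,A(i\beta)}$ \cite{Araki}.
\end{itemize}

\subsection{Correlation functions}

For localized observables with zero mean we put
\begin{equation}
(A,B)=\sum_x\av{A^*_x\cdot B},\qquad \|A\|^2=(A,A),\qquad F_A(k)=\sum_xe^{ikx}\av{A_x^*\cdot A}.
\end{equation}
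The function $F_A(k)$ is the limit of the variance of $n^{-1/2}\sum_{x=1}^ne^{-ikx}A_x$. So $\sqrt{F_A(k)}$ is a seminorm,
and it is invariant under the time evolution. Dividing by the null vectors of $\|\cdot\|$ and completing, we obtain the usual Hilbert space
of extensive observables (see \cite{Doyon}). We write $A\equiv B$ for equality in this space; in particular $A_x\equiv A$.
The time evolution acts in it as a strongly continuous unitary group $e^{it\cL}$, and $\dot A=i\cL A$ for localized $A$.

The reflection of the chain acts unitarily. The vector $S$ is even, while $j(s)$ is odd. Therefore
\begin{equation}\label{jS}
(j(s),S)=0 .
\end{equation}
The susceptibility $\chi=\|S\|^2/\dim\g$ is strictly positive (Lemma~\ref{L-chi}).

Let $\nu$ be the spectral measure of $\cL$ in the vector $j$. The Green--Kubo function is
\begin{equation}\label{D}
D(t)=\Re\int_0^\infty e^{-s/t}\,(j(s),j)\,ds=t\,U(t),\qquad U(t)=\int\frac{d\nu(\omega)}{1+\omega^2t^2}.
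\end{equation}
Note that $U(t)$ is non-increasing and $t^2U(t)$ is non-decreasing. Up to normalization, the \emph{Drude weight} is $\nu(\{0\})=\lim_{t\to\infty} U(t)$,
and the \emph{diffusion constant} is $\lim_{t\to\infty}D(t)$.

The function $D$ measures the width of the two-point function of local spins. Put
\begin{equation}
\sigma^2(t)=\Re\sum_xx^2\Bigl(\av{S_x(t)\cdot S}-\av{S_x\cdot S}\Bigr).
\end{equation}
By \eqref{cur}, $\sigma^2(t)=\int 2\omega^{-2}(1-\cos\omega t)\,d\nu$, and hence
\begin{equation}\label{Abel}
\frac1t\int_0^\infty e^{-s/t}\sigma^2(s)\,ds=2tD(t).
\end{equation}
Ballistic transport means $D(t)\sim t$, diffusion means $D(t)\sim1$, and KPZ scaling predicts $D(t)\sim t^{1/3}$.

\section{Main results\label{S-R}}

The first result excludes ballistic transport.

\begin{thm}\label{T-U}
For every chain satisfying \eqref{Y} and every $\beta\in[0,\infty)$,
\begin{equation}
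D(t)\le\frac{Ct}{\log t},\qquad t\ge2 .
\end{equation}
In particular, the spin Drude weight is zero.
\end{thm}

The proof is given in section~\ref{S-U}. The second result excludes diffusion. It involves the static coefficient
\begin{equation}\label{gamma}
\gamma=\sum_{r\ge1}(j,S\times S_r).
\end{equation}
The series converges exponentially by Lemma~\ref{L-Wick}.

\begin{thm}\label{T-L}
Suppose that \eqref{Y} holds and $\gamma\ne0$. Then
\begin{equation}
D(t)\ge c\,t^{1/7},\qquad t\ge1 .
\end{equation}
In particular, the spin diffusion constant is infinite. Moreover,
$\limsup_{t\to\infty}t^{-\alpha}D(t)=\infty$ for every $\alpha<\frac14(5-\sqrt{17})\approx0.219$.
\end{thm}

\begin{prop}\label{P-g}
For $\beta>0$ one has
\begin{equation}\label{gform}
\gamma=-\frac\theta\beta\sum_{r\ge1}r\,\av{S\cdot S_r}.
\end{equation}
The coefficient $\gamma$ is nonzero in each of the following cases:
\begin{itemize}
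\item[(a)] any chain satisfying \eqref{Y}, for $\beta=0$ and for all sufficiently small $\beta$;
\item[(b)] the $SU(N)$ ferromagnet $h=-P$, for all $N\ge2$ and all $\beta$;
\item[(c)] the spin-$\frac12$ antiferromagnet $h=P$, $N=2$, for all $\beta$.
\end{itemize}
\end{prop}

Theorem~\ref{T-L} is proved in section~\ref{S-L}, and Proposition~\ref{P-g} in section~\ref{S-O}.
In all the cases listed, the mean square width \eqref{Abel} of the spin correlation function lies between $c\,t^{8/7}$ and $Ct^2/\log t$.

In a finite chain one obtains the KPZ exponent itself as an upper bound on a relaxation time. Take the open chain $H=\sum_{x=1}^{L-1}h_{x,x+1}$, and let $\tau$ be
the normalized trace. For a profile $\varphi_x$ with $|\varphi_x|\le1$ put
\begin{equation}
m_x(t)=\sum_{y=1}^L\varphi_y\,\tau\bigl(S_x(t)\cdot S_y\bigr).
\end{equation}
This is the linear response of the polarization at infinite temperature, with initial value $m_x(0)=\varphi_x\,\tau(S\cdot S)$.

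\begin{thm}\label{T-O}
For all $L\ge2$, all $t>0$ and all profiles,
\begin{equation}
\Bigl|\frac1t\int_0^t\bigl(m_1(s)-m_L(s)\bigr)\,ds\Bigr|\le\frac{CL^{3/2}}t .
\end{equation}
\end{thm}

{\sl Remark.} For a domain wall the difference $m_1-m_L$ is initially of order one. Under diffusion it would remain so
up to times of order $L^2$. The proof of Theorem~\ref{T-O} is very short and is given in section~\ref{S-O}.

\section{Derivation of the lower bound\label{S-L}}

For any localized vector observable $X$ and any $T>0$, the Cauchy--Schwarz inequality for the vectors
$(1+T^2\cL^2)^{-1/2}j$ and $(1+T^2\cL^2)^{1/2}X$ gives
\begin{equation}\label{var}
|(j,X)|^2\le U(T)\bigl(\|X\|^2+T^2\|\dot X\|^2\bigr).
\end{equation}
We therefore look for a slowly evolving $X$ that overlaps with the current.

\subsection{The averaged current}

Let $\phi(s)=\frac32(1-|s|)_+^2$ and $\psi(s)=\frac12\sgn(s)(1-|s|)_+^3$. For $t\ge1$ we define
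\begin{equation}\label{ja}
\bj=\frac1t\int\phi(s/t)\,j(s)\,ds,\qquad a=\int\psi(s/t)\,j(s)\,ds .
\end{equation}
Both $\bj$ and $a/t$ are Hermitian and $t$-localized. Since $\psi'=\delta-\phi$, integration by parts gives
\begin{equation}\label{cob}
j+\dot a=\bj .
\end{equation}
The Fourier transform $\hat\phi(x)=6(x-\sin x)/x^3$ lies between two positive multiples of $(1+x^2)^{-1}$, and $\bj\equiv\hat\phi(t\cL)j$.
Hence
\begin{equation}\label{jbar}
(\bj,j)\ge c\,U(t),\qquad\|\bj\|^2\le C\,U(t),\qquad
\|\cL\bj\|^2\le C\int\frac{\omega^2\,d\nu}{(1+\omega^2t^2)^2}=-\frac{C}{2t}\,U'(t).
\end{equation}

\begin{lemma}\label{L-F}
For all real $k$ one has $F_a(k)\le Ct^2$ and $F_{\bj}(k)\le C\bigl(U(t)+k^2t^2\bigr)$.
\end{lemma}

{\sl Proof.} The seminorm $\sqrt{F_A(k)}$ is invariant under the time evolution, and $F_j$ is bounded. So \eqref{ja} gives $F_a\le Ct^2$ and
$F_{\bj}\le C$. By Lemma~\ref{L-Wick}, the Fourier coefficients of $F=F_{\bj}$ are bounded by $Ce^{-c|x|}$ for $|x|\ge K_1t$.
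Thus $F$ is the sum of a trigonometric polynomial of degree at most $K_1t$ and a function which is bounded by $C$ together with its second derivative.
The polynomial is then also bounded by $C$, and Bernstein's inequality gives $|F''|\le Ct^2$. Since $F\ge0$,
\[
F(k)\le F(k)+F(-k)\le2F(0)+Ct^2k^2 .
\]
It remains to use $F(0)=\|\bj\|^2$ and \eqref{jbar}.\qed

\medskip
We will multiply these observables by a distant factor. The norm of such a product factorizes.

\begin{lemma}\label{L-2}
Let $A$, $B$ be Hermitian $t$-localized vector observables and let $\ell\ge K_1t$. Let $w$ be a real function supported in $[\ell,3\ell]$
with $|w|\le C$, and put $\hat w(k)=\sum_re^{ikr}w(r)$. Then
\begin{equation}
\Bigl\|\sum_rw(r)\,A\times B_r\Bigr\|^2\le C\int_{-\pi}^\pi|\hat w(k)|^2F_A(k)F_B(-k)\,dk+Ce^{-c\ell}.
\end{equation}
\end{lemma}

{\sl Proof.} The left hand side equals
\[
\sum_{x,r,r'}w(r)w(r')\,f^{abc}f^{ade}\,\av{B^c_{x+r}A^b_x\,A^dB^e_{r'}} .
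\]
The four points have diameter at least $\max(\ell,|x|)$. By Lemma~\ref{L-Wick} we may replace the expectation by the sum of its three pairings,
with a total error $O(e^{-c\ell})$. The pairing $\av{B_{x+r}A_x}\av{AB_{r'}}$ vanishes after contraction with $f^{abc}$.
In the pairing $\av{B_{x+r}A}\av{A_xB_{r'}}$ the two distances satisfy $|x+r|+|r'-x|\ge2\ell$, so its sum over $x,r,r'$ is also $O(e^{-c\ell})$.
The last pairing gives
\[
\frac\theta{\dim\g}\sum_{x,r,r'}w(r)w(r')\av{A_x\cdot A}\av{B_{x+r-r'}\cdot B}
=\frac\theta{2\pi\dim\g}\int_{-\pi}^\pi|\hat w(k)|^2F_A(k)F_B(-k)\,dk .\qed
\]

\subsection{The truncated Yangian generator}

Fix a smooth function $G$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a large integer $\ell$ and $r\ge1$ put
\[
g(r)=G(r/\ell),\qquad\kappa(r)=g(r)-g(r+1),\qquad\kappa'(r)=\kappa(r)-\kappa(r-1),
\]
with $\kappa(0)=0$. The functions $\kappa$ and $\kappa'$ are supported in $[\ell,2\ell]$, and
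\begin{equation}\label{kap}
\sum_r\kappa(r)^2\le C\ell^{-1},\qquad\sum_r\kappa'(r)^2\le C\ell^{-3},\qquad\int_{-\pi}^\pi k^2|\hat\kappa(k)|^2dk\le C\ell^{-3}.
\end{equation}
We define
\begin{equation}
q=\sum_{r\ge1}g(r)\,S\times S_r,\qquad W(A)=\sum_r\kappa(r)\bigl(A\times S_{r+1}-S\times A_r\bigr).
\end{equation}

\begin{lemma}\label{L-q}
One has $\dot q\equiv W(j)$ and $\|q\|^2\le C\ell$. Moreover, $(j,q)\to\gamma$ as $\ell\to\infty$.
\end{lemma}

{\sl Proof.} For $r\ge2$ the time derivative of $S\times S_r$ is $(j_{-1}-j)\times S_r+S\times(j_{r-1}-j_r)$.
For $r=1$ it is, by \eqref{Y},
\[
j_{-1}\times S_1-S\times j_1+\lambda(S-S_1).
\]
The last term is null, because $S_1\equiv S$. This is the only place in this section where integrability is used.
Replacing $j_{-1}\times S_r$ by its translate $j\times S_{r+1}$ and summing with the weights $g(r)$, we get $W(j)$.

Next, $q\equiv\ell^{-1}\sum_{x=1}^\ell q_x$. The sum is a quadratic polynomial in the spins of an interval of length $3\ell$, with bounded coefficients.
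By Lemma~\ref{L-mom} its squared norm is at most $C\ell^3$. The last statement follows from \eqref{gamma}.\qed

\medskip
Lemma~\ref{L-2} gives $\|\dot q\|^2\le C/\ell$. Substituting $X=q$ into \eqref{var} we would obtain only $D(T)\ge c$, a bound of the type found in \cite{Prosen}.
We improve on this by removing the rapidly oscillating part of $W(j)$. Let $1\le t\le\ell/K_1$ and
\begin{equation}
X=q+W(a).
\end{equation}
By the Leibniz rule and \eqref{cur},
\[
\frac d{ds}W(a)(s)\Big|_{s=0}=W(\dot a)+\sum_r\kappa(r)\bigl(a\times(j_r-j_{r+1})-(j_{-1}-j)\times a_r\bigr).
\]
We sum by parts in $r$, and use Lemma~\ref{L-q} and \eqref{cob}. This gives
\begin{equation}\label{Xdot}
\dot X\equiv W(\bj)+\sum_r\kappa'(r)\bigl(a\times j_r+j\times a_r\bigr).
\end{equation}
Now we apply Lemma~\ref{L-2} to each sum, with $A$ and $B$ chosen among $S$, $j$, $\bj$ and $a/t$. Lemma~\ref{L-F} and \eqref{kap} yield
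\begin{equation}\label{Xest}
\|\dot X\|^2\le\frac C\ell\Bigl(U(t)+\frac{t^2}{\ell^2}\Bigr),\qquad\|X\|^2\le C\ell+\frac{Ct^2}\ell\le C\ell .
\end{equation}
The exponentially small errors have been absorbed in the powers of $\ell$. Finally, $(j,W(a))$ is a sum of three-point functions of diameter at least $\ell$,
so it is $O(e^{-c\ell})$ by Lemma~\ref{L-Wick}. Hence $|(j,X)|\ge|\gamma|/2$ for large $\ell$. Substituting \eqref{Xest} into \eqref{var} we arrive at the following inequality.

\begin{prop}\label{P-key}
Let $\gamma\ne0$. For all sufficiently large $\ell$, all $1\le t\le\ell/K_1$ and all $T>0$,
\begin{equation}\label{key}
c\le U(T)\left[\ell+\frac{T^2}\ell\Bigl(U(t)+\frac{t^2}{\ell^2}\Bigr)\right].
\end{equation}
\end{prop}

\subsection{The exponents}

Since $\gamma\ne0$, we have $\nu\ne0$, and so $U(T)\ge U(1)/T^2>0$ for $T\ge1$. It is enough to consider large $T$. Put $\mu=U(T)^{1/6}$.
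If $\mu>1/K_1$, then $D(T)\ge cT$ and there is nothing to prove. Otherwise we choose
\[
\ell=\lceil\mu T\rceil,\qquad t=\mu^2T .
\]
Since $\mu\ge cT^{-1/3}$, both $\ell$ and $t$ are large. Also $t\le\ell/K_1$ and $t\le T$. Monotonicity of $t^2U(t)$ gives
$U(t)\le T^2U(T)/t^2=\mu^2$, and we have $t^2/\ell^2\le\mu^2$. Therefore \eqref{key} gives $c\le\mu^7T$. It follows that
\[
D(T)=\mu^6T\ge c\,T^{1/7}.
\]

Suppose now that $D(t)$ is $O(t^\alpha)$ for some $0<\alpha<1$, so that $U(t)=O(t^{\alpha-1})$. We choose
\[
t=\ell^{2/(3-\alpha)},\qquad T=\ell^{(4-2\alpha)/(3-\alpha)} .
\]
Then $t/\ell\to0$, and both $U(t)$ and $t^2/\ell^2$ are $O(\ell^2/T^2)$. The right hand side of \eqref{key} is thus $O(T^{\alpha-1}\ell)$.
Letting $\ell\to\infty$ we find $(1-\alpha)(4-2\alpha)\le3-\alpha$, that is, $2\alpha^2-5\alpha+1\le0$. Hence $\alpha\ge\frac14(5-\sqrt{17})$.
This completes the proof of Theorem~\ref{T-L}.

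\section{Derivation of the upper bound\label{S-U}}

We now use the product of the two operators \eqref{MQ}. Put
\begin{equation}
Z_n=M_n\times Q_n,\qquad Y=\frac1n\bigl(Z_{2n}-Z_n\bigr).
\end{equation}
The observable $Z_n$ is a cubic polynomial in the spins of $[1,n]$. Lemma~\ref{L-mom} gives $\|Z_n\|^2\le Cn^4$, and so
\begin{equation}\label{Ynorm}
\|Y\|\le Cn .
\end{equation}
The next statement says that an observable of size much smaller than $n$ cannot distinguish $\dot Y$ from a multiple of the current.

\begin{prop}\label{P-Y}
Let $\bj$ be given by \eqref{ja} and let $n\ge K_1t$, $n\ge2$. Then
\begin{equation}\label{anom}
(\bj,\dot Y)=2\theta\chi\,(\bj,j)+O(e^{-cn}).
\end{equation}
\end{prop}

{\sl Proof.} A bond $(x,x+1)$ inside $[1,n]$ commutes with $M_n$. It also commutes with all of $Q_n$ except the term $S_x\times S_{x+1}$.
By \eqref{Y} the contributions of these terms telescope. Adding the bonds $(0,1)$ and $(n,n+1)$ we obtain
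\begin{equation}\label{MQdot}
\dot M_n=j_0-j_n,\qquad\dot Q_n=\lambda(S_1-S_n)+j_0\times(M_n-S_1)-(M_n-S_n)\times j_n .
\end{equation}
Thus $\dot Z_n=\Lambda_n-\Lambda'_n$, where
\[
\Lambda_n=j_0\times Q_n+M_n\times\bigl(\lambda S_1+j_0\times(M_n-S_1)\bigr)
\]
and $\Lambda_n'$ is the image of $\Lambda_n$ under the reflection $x\mapsto n+1-x$. Indeed, this reflection fixes $M_n$, changes the sign of $Q_n$, and
sends $j_0$ to $-j_n$. Since $\bj$ is odd,
\begin{equation}\label{half}
(\bj,\dot Y)=\frac2n\,(\bj,\Lambda_{2n}-\Lambda_n).
\end{equation}

The difference $\Lambda_{2n}-\Lambda_n$ is a sum of terms of three kinds, with $y,z\in[1,2n]$:
\[
\begin{array}{ll}
\lambda\,S_y\times S_1,\qquad&y>n;\\
j_0\times(S_y\times S_z),\qquad&y<z,\quad z>n;\\
S_y\times(j_0\times S_z),\qquad&z\ge2,\quad\max(y,z)>n.
\end{array}
\]
We multiply each of them by $\bj_x$, take the expectation, and sum over $x$. Every resulting configuration has diameter at least $n$, and at least
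$|x|-1$. So Lemma~\ref{L-Wick} applies, with a total error $O(e^{-cn})$.

The terms of the first kind give three-point functions, which are negligible. In the other terms, a pairing of $\bj_x$ with $S_y$ or $S_z$ gives zero after the
summation over $x$, by \eqref{jS}. So $\bj_x$ must be paired with $j_0$, and $S_y$ with $S_z$. Write $\av{S_y^bS_z^e}=\delta^{be}C_{y-z}$, so that $\sum_rC_r=\chi$.
The terms of the second kind then vanish. A term of the third kind gives $\theta\,C_{y-z}\,(\bj,j)$, because $f^{abc}f^{cdb}=\theta\delta^{ad}$.

By the exponential decay of $C_r$,
\[
\sum_{y=1}^m\sum_{z=2}^mC_{y-z}=m\chi+{\rm const}+O(e^{-cm}).
\]
Taking the difference of these expressions for $m=2n$ and $m=n$, we get
$(\bj,\Lambda_{2n}-\Lambda_n)=n\theta\chi\,(\bj,j)+O(e^{-cn})$. Together with \eqref{half} this proves \eqref{anom}.\qed

\medskip
We can now prove Theorem~\ref{T-U}. We may assume $\nu\ne0$. Take $n=\lceil K_1t\rceil$ with $t$ large. Since $\cL$ is self-adjoint,
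$|(\bj,\dot Y)|\le\|\cL\bj\|\,\|Y\|$. Using $\chi>0$ and the estimates \eqref{jbar}, \eqref{Ynorm} and \eqref{anom}, we obtain
\[
U(t)\le C\sqrt{-tU'(t)}+Ce^{-ct}.
\]
As $U(t)\ge U(1)/t^2$, the last term is less than $U(t)/2$ for large $t$. Therefore
\[
\frac d{dt}\,\frac1{U(t)}\ge\frac ct
\]
for large $t$. Integration gives $U(t)\le C/\log t$, which is the statement of the theorem.

\section{Other results\label{S-O}}

\subsection{The coefficient $\gamma$}

Here we prove Proposition~\ref{P-g}. Let $\beta>0$. For a localized vector observable $B$ put $p(B)=\sum_xx\av{S_x\cdot B}$.
Stationarity and \eqref{cur} give $p(\dot B)=-(j,B)$. We integrate this identity for $B=q(is)$ over $s\in[0,\beta]$ and use property (iii) of the thermal state:
\begin{equation}\label{kms}
\sum_xx\,\av{[q^a,S_x^a]}=p(q(i\beta))-p(q)=-i\int_0^\beta(j,q(is))\,ds .
\end{equation}
Since $[(S\times S_r)^a,S_r^a]=i\theta\,S\cdot S_r$, the left hand side is $i\theta\sum_rg(r)\,r\av{S\cdot S_r}$. On the right hand side,
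\[
\Bigl|\frac d{ds}(j,q(is))\Bigr|=|(j(is),\dot q)|\le C\|\dot q\|\le C\ell^{-1/2}.
\]
Letting $\ell\to\infty$ in \eqref{kms} we obtain \eqref{gform}.

(a) At $\beta=0$ the state is the trace $\tau$, and only the term with both spins in the support of $j$ contributes to \eqref{gamma}. By \eqref{Y},
\[
\gamma=\tau\bigl(i[h_{01},S_1]\cdot(S_0\times S_1)\bigr)=-\lambda\,\tau\bigl(S_1\cdot(S_0-S_1)\bigr)=\lambda\,\tau(S\cdot S)\ne0 .
\]
For small $\beta$ the sums in \eqref{gamma} converge uniformly and their terms are continuous. So $\gamma\ne0$ for small $\beta$.

In the cases (b) and (c) let $\beta>0$. The energy density is a non-increasing function of $\beta$, with negative derivative at $\beta=0$.
Hence $\av{S\cdot S_1}>0$ in the ferromagnet and $\av{S\cdot S_1}<0$ in the antiferromagnet.

(b) In a finite chain $e^{-\beta H}$ is a combination of permutations $\pi$ of the sites with non-negative coefficients, as in \cite{Toth}.
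The trace $\tr(\pi\,S\cdot S_r)$ is positive if $0$ and $r$ belong to the same cycle of $\pi$, and is zero otherwise.
So all terms of the sum in \eqref{gform} are non-negative, and the first one is positive.

(c) Put $e(r)=-\av{S\cdot S_r}$. The antiferromagnet is reflection positive with respect to the bond $(0,1)$ \cite{DLS}. This implies that the matrix
\[
-\av{S_{1-x}\cdot S_y}=e(x+y-1),\qquad x,y\ge1,
\]
is positive semi-definite. Its entries decay exponentially, and its quadratic form on the vector $(1,1,\dots)$ equals $\sum_rr\,e(r)$.
If this number were zero, the Cauchy--Schwarz inequality would give $\sum_{r\ge y}e(r)=0$ for every $y\ge1$. This contradicts $e(1)>0$.

\subsection{The open chain}

In the open chain the two external bonds are absent, and \eqref{MQdot} becomes
\begin{equation}\label{open}
\dot Q_L=\lambda(S_1-S_L).
\end{equation}
Put $\Phi=\sum_y\varphi_yS_y$. Then
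\[
\lambda\int_0^t\bigl(m_1(s)-m_L(s)\bigr)\,ds=\tau\bigl((Q_L(t)-Q_L)\cdot\Phi\bigr).
\]
Products of spins on different sets of sites are orthogonal with respect to $\tau$. Hence $\tau(Q_L\cdot Q_L)\le CL^2$ and $\tau(\Phi\cdot\Phi)\le CL$.
By the Cauchy--Schwarz inequality the right hand side is at most $CL^{3/2}$. This proves Theorem~\ref{T-O}.

\section*{Conclusion}

We have shown that spin transport in the $SU(N)$-invariant Heisenberg chain, and in every chain satisfying \eqref{Y}, is slower than ballistic at all
positive temperatures. It is faster than diffusive whenever $\gamma\ne0$. The proofs use neither the Bethe equations nor any hypothesis about their solutions.
The only input from integrability is the last relation in \eqref{Y}. This accounts for the independence of the phenomenon from the symmetry algebra, which was predicted in \cite{IDGVW}.

We have not proved the conjectured law $D(t)\sim t^{1/3}$ for the infinite chain. The loss in the lower bound has two sources.
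The averaging time $t$ in \eqref{key} is restricted by the light cone to $t\le\ell/K_1$, and the term $t^2/\ell^2$ comes from the passage from small to zero momentum in
Lemma~\ref{L-F}. If one could take $t=T$ and omit this term, the choice $\ell=T\sqrt{U(T)}$ would give exactly $D(T)\ge cT^{1/3}$.
An upper bound $D(t)\le Ct^{1-\delta}$ with $\delta>0$ is also open.

Finally, for the antiferromagnet with $N\ge3$ we have established $\gamma\ne0$ only at high temperature. By \eqref{gform}, what remains at lower temperatures is a purely static question:
one has to show that the total spins of the two halves of the chain are correlated.

\appendix

\section{Properties of the thermal state\label{A}}

\begin{lemma}\label{L-Wick}
There is a constant $K_1\ge1$ with the following property. Let $A^1,\dots,A^p$ be components of $t$-localized vector observables, translated to the points
$x_1,\dots,x_p$, and let the diameter $d$ of this set of points satisfy $d\ge K_1t$. Then $|\av{A^1\cdots A^p}|\le Ce^{-cd}$ for $p=2,3$, and
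\begin{equation}
\av{A^1A^2A^3A^4}=\av{A^1A^2}\av{A^3A^4}+\av{A^1A^3}\av{A^2A^4}+\av{A^1A^4}\av{A^2A^3}+O(e^{-cd}).
\end{equation}
\end{lemma}

{\sl Proof.} Between two consecutive points there is a gap of length at least $d/3$. We replace each factor by an approximation supported within distance $d/9$
of its point. If $K_1$ is large enough, the error is $O(e^{-cd})$. By \eqref{cl} the expectation then factorizes across the gap, with an error of the same order.
If one side of the gap contains a single factor, the product of the two expectations is $O(e^{-cd})$, since vector observables have zero mean. This covers $p=2,3$.
In the same way, every pairing that crosses the gap is $O(e^{-cd})$. For $p=4$ it remains to note that a pairing avoids the gap
only if there are two points on each side, and in this case it is the factorized expectation.\qed

\begin{lemma}\label{L-mom}
Let $p\le3$ and let $A$ be a vector observable whose components are combinations of monomials $S^{a_1}_{x_1}\cdots S^{a_p}_{x_p}$ with coefficients bounded by $C$,
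where all $x_i$ lie in an interval of length $n$. Then $\|A\|^2\le Cn^{p+1}$.
\end{lemma}

{\sl Proof.} The expectation $\av{A^*\cdot A}$ is a sum over $2p$-tuples of points. For a given tuple, let $d$ be the largest distance from one of its points to the nearest
other point. We apply \eqref{cl} on both sides of the point where it is attained. Since the spin has zero mean, the corresponding term is $O(e^{-cd})$.
A tuple with a given $d$ splits into at most $p$ groups, each of diameter at most $2pd$. So there are at most $Cn^p(d+1)^p$ such tuples. Summing over $d$ we get
$\av{A^*\cdot A}\le Cn^p$.

In the sum $\|A\|^2=\sum_x\av{A_x^*\cdot A}$, each term with $|x|\le2n$ is bounded by $\av{A^*\cdot A}$. By \eqref{cl}, the remaining terms contribute at most $Cn^{2p}e^{-cn}$.\qed

\begin{lemma}\label{L-chi}
The susceptibility $\chi$ is strictly positive.
\end{lemma}

{\sl Proof.} Choose a Hermitian generator $S^z$ and a nonzero root vector $E$ at the origin such that $[S^z,E]=E$.
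For a finite interval $I$ containing the origin put $S^z_I=\sum_{x\in I}S^z_x$. By property (iii) of the thermal state,
\[
\av{S^z_I\,EE^*}=\av{E\,S^z_IE^*}+\av{EE^*}=\av{S^z_I\,E^*E(i\beta)}+\av{EE^*}.
\]
If $\chi=0$, the Cauchy--Schwarz inequality gives $\sum_x\av{S_x^zB}=0$ for every localized $B$. Letting $I$ increase to $\mathbb Z$ we would get $\av{EE^*}=0$.
This is impossible: the representation $V$ is irreducible, so the restriction of the state to one site is the normalized trace.\qed

\end{document}
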